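\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}

\title[Contact process in an arbitrary environment]{Complete convergence for the contact process in an arbitrary environment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the contact process on a graph of polynomial growth, for instance on $\Z^d$ or on any of its infinite connected subgraphs. The infection rates $\kappa\lambda_e$ and the recovery rates are bounded and bounded away from zero, but otherwise arbitrary. We prove that the complete convergence theorem holds for all but countably many values of the intensity $\kappa$. Above the critical point, it holds exactly where the survival probabilities are left-continuous. In particular, there is never a phase of weak survival. No stationarity, independence or lattice symmetry is assumed. The proof replaces block renormalization by a sharp threshold argument in the time direction.

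\smallskip
\noindent\emph{Key words}: contact process, inhomogeneous environment, random environment, complete convergence, weak survival, sharp threshold.
\end{abstract}

\maketitle

\section{Introduction}

This article describes the long-time behaviour of the contact process in an environment on which no probabilistic assumption is made. The process lives on an infinite connected graph of polynomial growth. A site $x$ recovers at rate $\mu_x$, and the infection crosses an edge $e$, in either direction, at rate $\kappa\lambda_e$. The numbers $\mu_x$ and $\lambda_e$ only have to stay in a compact subset of $(0,\infty)$. The environment may thus contain subcritical, critical and supercritical regions of all sizes, arranged in any way.

The main result reads as follows. For every $\kappa$ outside a countable set and every initial configuration $A$, the law of the infected set $\xi^A_t$ converges to
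$$(1-\theta_\kappa(A))\,\delta_\varnothing+\theta_\kappa(A)\,m_\kappa ,$$
where $\theta_\kappa(A)$ is the probability that some site of $A$ has an infinite progeny, and $m_\kappa$ is the upper invariant measure. Consequently, the thresholds for global and for local survival coincide in every such environment.

For the homogeneous process on $\Z^d$, complete convergence throughout the supercritical phase comes from the renormalization of Bezuidenhout and Grimmett~\cite{BG}; see~\cite{Lig}. In random environment, much of the literature deals with conditions for survival or extinction (Liggett~\cite{Lig92}, Klein~\cite{Kl}, Newman and Volchan~\cite{NV}). Two results on complete convergence are close to ours.
\begin{itemize}
\item Garet and Marchand~\cite{GM} prove it, together with an asymptotic shape theorem, in stationary ergodic environments in which every rate exceeds the homogeneous critical value. They point out that the hardest problem is to draw conclusions from survival alone, as~\cite{BG} does in the homogeneous case.
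\item Chen and Yao~\cite{CY,YC} adapt the renormalization to independent, identically distributed environments in a half-space.
\end{itemize}
The first method compares the process with a homogeneous supercritical one. The second uses the invariance and the independence of the environment.

Without such assumptions, the picture is known to be complicated. Madras, Schinazi and Schonmann~\cite{MSS} show that deterministic inhomogeneities can produce survival at the critical point. Salzano and Schonmann~\cite{SS1,SS2} study general graphs of bounded degree, on which complete convergence can fail and the survival probability can jump above the critical point. Some restriction on the growth of the graph is needed: on trees, the process can survive while leaving every finite set, for a whole interval of rates (Pemantle~\cite{Pe}; see also Pemantle and Stacey~\cite{PS}). Finally, Bramson, Durrett and Schonmann~\cite{BDS} show that on $\Z$ the process may survive without growing linearly. In our generality, one can therefore expect neither linear growth nor a comparison with supercritical oriented percolation, and we prove neither.

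The only invariances left are translation and reversal of time. We use them, together with a small increase of $\kappa$ (a sprinkling), to study \emph{anchors}. These are sites that reinfect themselves, with a probability that is not too small, over a long range of times. The argument has three parts.

First, a sharp threshold inequality shows that sprinkling multiplies the lifetime of an anchor by a large factor. Deriving sharp thresholds from symmetry goes back to Friedgut and Kalai~\cite{FK}, and van den Berg~\cite{vdB} applied such inequalities to the contact process. Here the symmetry is translation in time, and we rely on Keller's entropy influences~\cite{Ke}.

Second, we show that the infection can neither last long nor travel far without meeting an anchor. The statement about travelling is the heart of the proof, and it is what excludes weak survival. It uses a decomposition along pivotal edges, as in Menshikov~\cite{Me}, and a restart procedure that resembles the survival mechanism on a star~\cite{Pe}.

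Third, a surviving forward process and a surviving backward process both settle on anchors, and stay there much longer than is needed to go from one anchor to the other. We make them meet by sprinkling on the boundary of an explored cluster, following Grimmett and Marstrand~\cite{GrM}. Each time $t$ is treated on its own, so that the sprinklings do not accumulate over scales.

\section{Model and results}

\subsection{Environment}
Let $G=(V,E)$ be an infinite connected graph, with graph distance $d$. Write $B^x_r$ for the ball of centre $x$ and radius $r$. We assume that, for some $D\ge2$,
$$|B^x_r|\le (r+1)^D\qquad\text{for all $x\in V$ and $r\ge0$}.$$
In particular the degrees are bounded. An \emph{environment} is a pair of families $(\lambda_e)_{e\in E}$ and $(\mu_x)_{x\in V}$ with values in $[1/R,R]$, for some $R\ge1$. The graph and the environment are fixed. Edges of rate zero are simply removed from the graph.

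\subsection{The graphical construction}
We use the construction of Harris~\cite{Ha} on $V\times\R$. Above each site $x$, place \emph{marks} at rate $\mu_x$. For each ordered pair $(x,y)$ of neighbours, place \emph{arrows} from $x$ to $y$ at rate $\kappa\lambda_{\{x,y\}}$. These Poisson processes are independent, and $\P_\kappa$ denotes their law. An open path moves forward in time, avoids the marks, and may follow the arrows. We write $(x,r)\to(y,r')$ if an open path joins these two points, and
$$\xi^A_t=\{y:\ A\times\{0\}\to(y,t)\}.$$
The process \emph{in} $\Lambda\subset V$ uses only the paths that stay in $\Lambda$. An event is increasing if it is preserved by adding arrows and removing marks. Increasing events are positively correlated (Harris' inequality).

Reversing time and all the arrows preserves $\P_\kappa$. Hence the \emph{backward process} from $B\times\{t\}$, defined by $\hat\xi_r=\{x:(x,r)\to B\times\{t\}\}$, is a contact process run backward in time.

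Let $\theta_\kappa(A)$ be the probability that an open path of infinite duration starts from $A\times\{0\}$. The upper invariant measure is characterized by $m_\kappa(\{\eta:\eta\cap B\ne\varnothing\})=\theta_\kappa(B)$ for finite $B$. Set $\kappa_c=\inf\{\kappa:\theta_\kappa(x)>0\}$, which does not depend on $x$. We call $\kappa$ \emph{regular} if, for every $x$, the nondecreasing function $\kappa'\mapsto\theta_{\kappa'}(x)$ is left-continuous at $\kappa$. All but countably many values are regular.

\subsection{Sprinkling}
Fix $\kappa$. For $s\in[0,1]$, let $\P^s$ be the law with arrow rates $e^s\kappa\lambda_e$ and mark rates $e^{-s}\mu_x$. This is the process of intensity $e^{2s}\kappa$, slowed down by the factor $e^s$. We couple these laws: to go from $s$ to $s+\eps$, add independent arrows, and erase each mark independently with probability $1-e^{-\eps}$.

All the sprinkling parameters below are understood to lie in $[0,1]$. The positive constants $c$ and $C$ may change from line to line. They depend only on $D$, $R$, $\kappa$ and the fixed amount $\eps$ of sprinkling. The phrase ``for $U$ large'' has the same meaning.

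Let $K^s_\Lambda(x,y;t)$ be the $\P^s$-probability that $(x,0)\to(y,t)$ in $\Lambda$. We omit $\Lambda$ when $\Lambda=V$. This quantity is nondecreasing in $s$ and $\Lambda$, it is symmetric in $x$ and $y$, and
$$K^s_\Lambda(x,z;t+t')\ge K^s_\Lambda(x,y;t)\,K^s_\Lambda(y,z;t').$$
In particular,
\begin{equation}\label{return}
K^s_\Lambda(x,x;2t)\ge K^s_\Lambda(x,y;t)^2 .
\end{equation}
A process slowed down by a factor $\vartheta\in[e^{-\eps},e^{\eps}]$ is dominated by the sprinkled process, so that
\begin{equation}\label{change}
K^{s+\eps}_\Lambda(x,y;\vartheta t)\ge K^s_\Lambda(x,y;t).
\end{equation}
By Harris' inequality, forbidding marks on two unit segments gives, for integers $k\le k'$,
\begin{equation}\label{local}
\P^s\big(\{x\}\times[k,k+1]\to\{y\}\times[k',k'+1]\text{ in }\Lambda\big)\le C\,K^s_\Lambda(x,y;k'+1-k).
\end{equation}
Finally, counting sequences of arrows gives
\begin{equation}\label{speed}
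K^s(x,y;t)\le e^{-d(x,y)}\qquad\text{if }t\le c\,d(x,y).
\end{equation}

\subsection{Organization of the article and results}
Section~\ref{sec:meet} explains how to make a forward and a backward process meet. Section~\ref{sec:prolong} shows that sprinkling prolongs the life of a site. With these two tools, we prove in Section~\ref{sec:cc} the following estimate, which is uniform in the graph and in the environment.

\begin{theorem}\label{main}
Let $\kappa<\kappa'$, and let $A$ and $B$ be finite and nonempty. For all $t\ge t_0$,
$$\P_{\kappa'}(\xi^A_t\cap B\ne\varnothing)\ \ge\ \theta_\kappa(A)\,\theta_\kappa(B)-\exp\Big(-\frac{\log t}{(\log\log t)^{15}}\Big),$$
where $t_0$ depends only on $D$, $R$, $\kappa$, $\kappa'$ and the diameter of $A\cup B$.
\end{theorem}

\begin{theorem}[Complete convergence theorem]\label{cc}
If $\kappa$ is regular, then for every $A\subset V$ the law of $\xi^A_t$ under $\P_\kappa$ converges weakly, as $t\to\infty$, to
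$$(1-\theta_\kappa(A))\,\delta_\varnothing+\theta_\kappa(A)\,m_\kappa .$$
In particular, every invariant measure is a mixture of $\delta_\varnothing$ and $m_\kappa$.
\end{theorem}

\begin{coro}\label{strong}
\begin{enumerate}
\item For every $\kappa>\kappa_c$ and all $x,y\in V$, we have $\liminf_{t\to\infty}\P_\kappa(y\in\xi^x_t)>0$. Thus global and local survival have the same threshold.
\item If $\kappa$ is regular and $A$ is finite, then almost surely on the event of survival, every site is infected at arbitrarily large times.
\item If $\kappa>\kappa_c$ is not regular, the conclusion of Theorem~\ref{cc} fails.
\end{enumerate}
\end{coro}

In the setting of~\cite{GM}, the comparison with the homogeneous critical value is thus not needed for complete convergence.

\begin{coro}\label{stat}
Let $\nu$ be a translation invariant law on the environments of $\Z^d$, $d\ge1$. There is a deterministic countable set such that, for every $\kappa$ outside this set, the conclusion of Theorem~\ref{cc} holds for $\nu$-almost every environment.
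\end{coro}

The proof of Theorem~\ref{main} also needs the next proposition. It says that a finite graph which can be crossed at a small cost sustains the infection for a very long time.

\begin{prop}\label{cross}
Fix $\eps>0$. For $U$ large, the following holds. Let $|\Lambda|\le e^{U/4}$, and suppose that there are $x,y\in\Lambda$ and $t\le e^U$ with
$$d(x,y)\ge\exp\big((\log U)^{10}\big)\qquad\text{and}\qquad K^s_\Lambda(x,y;t)\ge e^{-3U}.$$
Then under $\P^{s+\eps}$, the process in $\Lambda$ started from $\Lambda$ is alive at time $e^U$ with probability at least $U^{-C}$.
\end{prop}

We admit this proposition in Section~\ref{sec:cc} and prove it in Section~\ref{sec:cross}. An appendix contains the proof of the sharp threshold inequality used in Section~\ref{sec:prolong}.

\section{Meeting of a forward and a backward process}\label{sec:meet}

\subsection{Successive attempts}
Let $(\cF_r)$ be the filtration of the graphical construction.

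\begin{lemma}\label{attempts}
Let $\tau_1\le\dots\le\tau_n$ be stopping times. On $\{\tau_i<\infty\}$, suppose that we choose, on the basis of $\cF_{\tau_i}$, a region $\mathcal R_i\subset V\times[\tau_i,\infty)$ and an event $\cE_i$ that depends only on the Poisson points in $\mathcal R_i$. If the regions are disjoint and $\P(\cE_i\mid\cF_{\tau_i})\ge p$ for every $i$, then
$$\P(\tau_n<\infty\text{ and no }\cE_i\text{ occurs})\le(1-p)^n .$$
\end{lemma}

\begin{proof}
Given $\cF_{\tau_n}$, the event $\cE_n$ is independent of $(\cE_1,\dots,\cE_{n-1})$. The result follows by induction.
\end{proof}

We shall also use a standard bound. Consider finitely many events, adapted to a discrete filtration, with conditional probabilities $p_k$ given the past. If $N$ is the number of those that occur, then $\E\exp(-N+(1-e^{-1})\sum_kp_k)\le1$. Hence, for $a>0$,
\begin{equation}\label{count}
\P\Big(\sum\nolimits_kp_k\ge a,\ N\le a/4\Big)\le e^{-a/4}.
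\end{equation}

\subsection{Bridges}
Let $A$ and $B$ be finite. At parameter $s$, let $\xi$ be the forward process from $A\times\{0\}$ and $\hat\xi$ the backward process from $B\times\{t\}$. A \emph{cell} is a set $\Lambda\times[a,b)\subset V\times[0,t]$. We say that it is \emph{$\beta$-bridged} if there are times $a\le r<r'<b$ and sites $x\in\xi_r$, $y\in\hat\xi_{r'}$ with $K^s_\Lambda(x,y;r'-r)>\beta$.

\begin{lemma}\label{meet}
Fix a finite family of disjoint cells. The probability that at least $n$ of them are $\beta$-bridged, but that no open path joins $A\times\{0\}$ to $B\times\{t\}$ at parameter $s+\eps$, is at most $(1-(1-e^{-\eps})\beta)^n$.
\end{lemma}

\begin{proof}
By right-continuity of $\xi$, it suffices to prove the bound when $r$ is restricted to a grid $2^{-k}\Z$, and then to let $k\to\infty$.

Condition on the backward cluster $\cD=\{(x,r):0\le r\le t,\ x\in\hat\xi_r\}$. We may assume that it does not meet $A\times\{0\}$. The set $\cD$ is a finite union of vertical segments. There is a mark at the lower end of each segment that does not reach time $0$, and no arrow enters $\cD$ from outside. The backward exploration of $\cD$ reveals nothing about the other marks outside $\cD$, the arrows that point outside $\cD$, or the sprinkling. The process $\xi$ stays outside $\cD$ and is adapted to these fresh variables.

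Each bridged cell gives a stopping time, namely the first $r$ at which it is bridged. At that time we choose $x$, $y$ and $r'$ and make an attempt, which succeeds if $(x,r)$ is joined to $\cD$ inside $\Lambda\times[r,r']$ at parameter $s+\eps$. One success joins $A\times\{0\}$ to $B\times\{t\}$.

To bound the probability of success, complete the fresh variables in $\Lambda\times[r,r']$ to a configuration of law $\P^s$. To do so, ignore the marks at the lower ends of $\cD$, and add independent auxiliary marks in $\cD$ and auxiliary arrows pointing into $\cD$. With probability at least $\beta$, this configuration contains a path from $(x,r)$ to $(y,r')$. Choose one, and stop it when it first enters $\cD$. It enters either through the lower end of a segment or along an auxiliary arrow.

In the first case, the sprinkling erases the blocking mark with probability $1-e^{-\eps}$. For the second case, note that $1-e^{-\eps}\le e^\eps-1$. We can therefore couple the auxiliary arrows with the sprinkling so that each of them, independently with probability $1-e^{-\eps}$, is a sprinkled arrow. In both cases, the attempt succeeds with conditional probability at least $(1-e^{-\eps})\beta$. The attempts use disjoint regions, and Lemma~\ref{attempts} applies, conditionally on $\cD$.
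\end{proof}

\section{Prolonging the life of a site}\label{sec:prolong}

\subsection{A sharp threshold in time}
The graphical construction also makes sense on $\Lambda\times(\R/n\Z)$, which we view as a periodic configuration on $\Lambda\times\R$.

\begin{prop}\label{sharp}
Let $U$ be large, $|\Lambda|\le e^U$, and let $n$ be an integer with $2\le n\le e^{3U}$. Let $\cE$ be an increasing event on $\Lambda\times(\R/n\Z)$ that is invariant under integer rotations and is determined by the connections between points of $\Lambda\times\Z$. Put $p(s)=\P^s(\cE)$. Whenever $p(1-p)\ge e^{-U}$,
$$\frac{d}{ds}\log\frac{p}{1-p}\ \ge\ c\,\frac{\log n}{\log U}.$$
\end{prop}

The proof is given in the appendix.

\subsection{Chains}
Fix $\Lambda$, a site $y\in\Lambda$ and an even integer $g$. A \emph{chain} at $y$ is a sequence of integers $k_0<\dots<k_q$ such that, for each $i<q$, we have $k_{i+1}-k_i\le g$ and $(y,k_i)\to(y,k_{i+1})$ in $\Lambda$. It \emph{covers} $[a,b]$ if $k_0\le a$ and $k_q\ge b$. Let $\cC[a,b]$ be the event that some chain covers $[a,b]$. This event depends only on the time interval $[a-g,b+g]$.

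\begin{lemma}\label{prolong}
Fix $\eps>0$, and let $U$ be large. Suppose that $|\Lambda|\le e^U$, $g\le e^U$, $\beta\le1/U$, and
$$\Gamma:=\frac{\log g}{(\log U)^2\log(1/\beta)}\ge1 .$$
If $K^s_\Lambda(y,y;r)\ge\beta$ for all $r\in[g/2,2g]$, then
\begin{gather}
\P^{s+\eps}\big(\cC[0,ge^\Gamma]\big)\ge1-\exp\Big(-\frac{\log g}{(\log U)^2}\Big),\label{chain}\\
K^{s+\eps}_\Lambda(y,y;r)\ge\beta^3\qquad\text{for all }r\in[g/2,ge^\Gamma].\label{hold}
\end{gather}
\end{lemma}

\begin{proof}
\emph{Fixing the ends of a chain.} Let $W_1<W_2$ be two intervals of integers, and let $p$ be the probability that a chain starts in $W_1$ and ends in $W_2$. Let $a<W_1$ and $b>W_2$ be times such that $W_1-a$ and $b-W_2$ are contained in $[g/2,2g]$. We claim that, at any parameter at least $s$,
\begin{equation}\label{ends}
\P\big(\text{some such chain has }(y,a)\to(y,k_0)\text{ and }(y,k_q)\to(y,b)\text{ in }\Lambda\big)\ge\beta^2p .
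\end{equation}
Indeed, the first element of $W_2$ at which such a chain ends is a stopping time. By the Markov property, we can add the connection to $(y,b)$ at the cost of a factor $\beta$. The same argument in reversed time adds the connection from $(y,a)$.

\emph{Doubling.} For $n=20\cdot2^jg$, $j\ge0$, let $p_n$ be the probability, on the circle $\R/3n\Z$, that some integer rotation of $\cC[0,n]$ occurs. Every arc of length $n$ contains one of the twelve arcs of length $n/2$ that start at a multiple of $n/4$. By Harris' inequality,
\begin{equation}\label{root}
1-\P(\cC[0,n/2])\le(1-p_n)^{1/12}.
\end{equation}
Suppose that $p_n\ge1/2$ at some parameter at least $s$. Then $\P(\cC[0,n/2])\ge c$. A chain that covers $[0,n/2]$ visits both $\{0,\dots,g-1\}$ and $\{n/2-g+1,\dots,n/2\}$. We can therefore choose a half $W_1$ of the first set and a half $W_2$ of the second so that a chain goes from $W_1$ to $W_2$ with probability at least $c/4$.

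Apply~\eqref{ends} with $a=\max W_1-g$ and $b=\min W_2+g$. The two added connections last at most $g$, so that we obtain a chain from $a$ to $b$, with probability at least $c\beta^2$. Since $b-a\ge n/2$, four consecutive translates of this event produce a chain that covers an interval of length $2n$. Thus, at the same parameter,
$$p_n\ge1/2\quad\Longrightarrow\quad p_{2n}\ge(c\beta^2)^4\ge\beta^{20}.$$

\emph{Iteration.} At parameter $s$ we have $p_{20g}\ge\beta^{20}\ge2e^{-U}$. By Proposition~\ref{sharp}, a sprinkling of
$$C\,\frac{\log(1/\beta)\log U}{\log g}=\frac{C}{\Gamma\log U}$$
brings $p_n$ from $\beta^{20}$ to $1/2$. We alternate this step with the doubling step. After at most $C\Gamma$ rounds, we reach an $n$ with $2ge^\Gamma\le n\le20ge^\Gamma$ and $p_n\ge1/2$. The total sprinkling used is at most $C/\log U\le\eps/2$.

With the remaining sprinkling, Proposition~\ref{sharp} gives $1-p_n\le\exp(-c\log g/\log U)$ at parameter $s+\eps$. Now~\eqref{chain} follows from~\eqref{root}.

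For $r\le5g$, the bound~\eqref{hold} follows by concatenating at most three connections. For larger $r$, apply~\eqref{ends} with $a=0$, $b=r$, $W_1=[g,2g]\cap\Z$ and $W_2=[r-2g,r-g]\cap\Z$. By~\eqref{chain}, we have $p\ge1/2\ge\beta$.
\end{proof}

\section{Complete convergence theorems}\label{sec:cc}

\begin{proof}[Proof of Theorem~\ref{main}]
Choose $\eps\le1/4$ with $e^{8\eps}\kappa\le\kappa'$, and fix $o\in A$. In this proof, constants may also depend on the diameter of $A\cup B$. For $t$ large, put
$$u=\log t,\qquad U=u^2,\qquad \ell=\big\lceil e^{(\log U)^{10}}\big\rceil,\qquad L=\big\lfloor e^{u/(\log u)^{14}}\big\rfloor,\qquad T=t/L^{6D}.$$
Let $g$ be the largest even integer not exceeding $T/L$, and let $\beta=\ell^{-7D}$. Note that $L$ exceeds any fixed power of $\ell$ when $t$ is large. We call an event \emph{negligible} if its probability is $O(L^{-2})$. We shall prove that
\begin{equation}\label{goal}
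\P^{4\eps}(\xi^A_t\cap B\ne\varnothing)\ge\theta_\kappa(A)\theta_\kappa(B)-O(L^{-2}).
\end{equation}
The theorem follows, since $\P^{4\eps}$ is a constant time change of the process of intensity $e^{8\eps}\kappa$.

\medskip
\noindent\emph{Step 1: anchors.} Call $y$ an \emph{anchor} if, under $\P^\eps$, the process in $B^y_{2\ell}$ started from $y$ is alive at time $g$ with probability at least $\ell^{-2D}$. In that case, for each $r\le g$, some site of this ball is infected at time $r$ with probability at least $\ell^{-2D}(2\ell+1)^{-D}$. By~\eqref{return},
\begin{equation}\label{anchor}
K^\eps_{B^y_{2\ell}}(y,y;r)>\beta\qquad\text{for all }r\le2g .
\end{equation}
Lemma~\ref{prolong} applies with $\Lambda=B^y_{2\ell}$. Here $\Gamma\ge cu/(\log u)^{12}$, so that $ge^\Gamma\ge t$. We obtain
\begin{equation}\label{anchor2}
K^{2\eps}(y,y;r)\ge\beta^3\qquad\text{for all }r\le t .
\end{equation}
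Moreover, by~\eqref{chain} and a union bound, the following holds outside a negligible event:
\begin{equation}\label{allchains}
\text{at parameter $2\eps$, every anchor in $B^o_L$ has a chain that covers $[0,t]$.}
\end{equation}

\medskip
\noindent\emph{Step 2: paths cannot avoid the anchors.} We show that, at parameter $0$ and outside a negligible event,
\begin{equation}\label{visit}
\begin{gathered}
\text{every open path in $B^o_L\times[0,T]$ that lasts a time $ug$,}\\
\text{or that joins two sites at distance at least $\ell$, visits an anchor.}
\end{gathered}
\end{equation}
For $x\in B^o_L$, let $\Lambda_x$ be the set of sites of $B^x_\ell$ that are not anchors. Under $\P^\eps$, the process in $\Lambda_x$ started from $\Lambda_x$ is alive at time $g$ with probability at most $(\ell+1)^D\ell^{-2D}\le1/\ell$.

This has two consequences. First, by the Markov property, the probability that it is alive at time $(u-1)g$ is at most $\ell^{-(u-2)}$. Second, $1/\ell$ is smaller than any fixed negative power of $U$, and $g\le e^U$. By Proposition~\ref{cross}, we thus have $K^0_{\Lambda_x}(x,z;r)<e^{-3U}$ whenever $x,z\in\Lambda_x$, $d(x,z)=\ell$ and $r\le e^U$.

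A path that violates~\eqref{visit} and starts from $x$ either stays in $\Lambda_x$ for a time $ug$, or reaches distance $\ell$ from $x$ inside $\Lambda_x$. A union bound over sites and integer times, together with~\eqref{local}, shows that this has probability at most $1/t$.

\medskip
\noindent\emph{Step 3: accessible anchors.} An anchor $y\in B^o_L$ is \emph{accessible} if, under $\P^0$, the process started from $A\cup B$ infects $y$ by time $T$ with probability at least $L^{-2D}$. The event that $\xi^A$ infects an inaccessible anchor of $B^o_L$ by time $T$, at parameter $0$, has probability at most $(L+1)^DL^{-2D}$. It is negligible.

If $y$ is accessible, then~\eqref{anchor2} and the Markov property at the first infection of $y$ give some $a\in A\cup B$ with $K^{2\eps}(a,y;T)\ge cL^{-2D}\beta^3$. Let $y'$ be another accessible anchor, or the same one, with corresponding site $a'$. We go from $y$ to $a$ in time $T$, from $a$ to $a'$ in time $1$, from $a'$ to $y'$ in time $T$, and finally from $y'$ to itself. This gives
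\begin{equation}\label{link}
K^{2\eps}(y,y';r)\ge cL^{-4D}\beta^9>L^{-5D}\qquad\text{for all }r\in[2T+1,t].
\end{equation}

\medskip
\noindent\emph{Step 4: a surviving process settles on an anchor.} We claim that, outside a negligible event, if $\xi^A_T\ne\varnothing$ at parameter $0$, then
\begin{equation}\label{settle}
\begin{gathered}
\text{at parameter $3\eps$, there is an accessible anchor that $\xi^A$ infects}\\
\text{at least once in every interval of length $g$ contained in $[3T,t]$.}
\end{gathered}
\end{equation}
Let $t_1=\lceil2T\rceil$. Let $B'$ be the set of sites $z$ with the following property at parameter $2\eps$: the point $(z,t_1)$ is joined to some $(y,k)$, where $y$ is an accessible anchor, $t_1\le k\le t_1+g$, and a chain at $y$ starts at time $k$ and ends after time $t$. The set $B'$ is finite and depends only on the configuration after time $t_1$. If $A\times\{0\}\to B'\times\{t_1\}$ at parameter $3\eps$, then~\eqref{settle} holds.

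Condition on $B'$. We apply Lemma~\ref{meet} with $s=2\eps$ to the forward process from $A\times\{0\}$ and the backward process $\hat\xi$ from $B'\times\{t_1\}$. Under~\eqref{allchains}, the process $\hat\xi$ contains each accessible anchor at least once in every interval $(r,r+g]$ with $0\le r\le T$. By~\eqref{anchor}, a visit of $\xi^A$ to an accessible anchor $y$ at a time $r\le T$ thus makes every cell containing $B^y_{2\ell}\times[r,r+g]$ a $\beta$-bridged cell.

Take a path from $A\times\{0\}$ to time $T$ that is open at parameter $0$. We work outside the negligible events of Steps 1 to 3, and distinguish two cases.
\begin{itemize}
\item The path stays in $B^o_L$. By~\eqref{visit}, it visits an accessible anchor during each interval $[2iug,(2i+1)ug]\subset[0,T]$. The corresponding cells $V\times[2iug,(2i+2)ug)$ are bridged, and there are at least $L/(3u)$ of them.
\item The path leaves $B^o_L$. For each integer $i$ with $1\le i\le L/(10\ell)-1$, it first crosses the shell $\{z:(10i+4)\ell\le d(o,z)\le(10i+6)\ell\}$. By~\eqref{visit}, it visits an accessible anchor there. The cell $\{z:10i\ell\le d(o,z)<10(i+1)\ell\}\times[0,t_1)$ is then bridged.
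\end{itemize}
In both cases, at least $\sqrt L$ cells are bridged, in one of two deterministic families of disjoint cells. Since $2(1-c\beta)^{\sqrt L}=O(L^{-2})$, Lemma~\ref{meet} proves the claim.

\medskip
\noindent\emph{Step 5: the meeting.} Apply Step 4 also in reversed time, to the backward process $\hat\xi$ from $B\times\{t\}$. At parameter $0$, the survival of $\xi^A$ during $[0,T]$ and that of $\hat\xi$ during $[t-T,t]$ are independent events. Hence, with probability at least $\theta_\kappa(A)\theta_\kappa(B)-O(L^{-2})$, there are two accessible anchors $y$ and $y'$ with the following property at parameter $3\eps$: in every interval of length $g$ contained in $[3T,t-3T]$, the process $\xi^A$ visits $y$ and the process $\hat\xi$ visits $y'$.

By~\eqref{link}, each cell $V\times[4iT,4(i+1)T)$ contained in $V\times[3T,t-3T]$ is then $L^{-5D}$-bridged. There are at least $L^{6D}/5$ such cells. Lemma~\ref{meet}, with $s=3\eps$, gives~\eqref{goal}.
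\end{proof}

\begin{proof}[Proof of Theorem~\ref{cc}]
We must show that, for every finite $B$,
\begin{equation}\label{limit}
\P_\kappa(\xi^A_t\cap B\ne\varnothing)\longrightarrow\theta_\kappa(A)\theta_\kappa(B).
\end{equation}
First let $A$ be finite. On the event in~\eqref{limit}, the forward process from $A$ and the backward process from $B$ both survive for a time $t/2$, and these two events are independent. This gives the upper bound. For $\kappa_0<\kappa$, Theorem~\ref{main} bounds the lower limit from below by $\theta_{\kappa_0}(A)\theta_{\kappa_0}(B)$. By the monotone coupling,
$$\theta_\kappa(A)-\theta_{\kappa_0}(A)\le\sum_{x\in A}\big(\theta_\kappa(x)-\theta_{\kappa_0}(x)\big),$$
and similarly for $B$. Since $\kappa$ is regular, letting $\kappa_0\uparrow\kappa$ proves~\eqref{limit}.

Now let $A$ be infinite, and let $A_n\uparrow A$ be finite sets. Since $\theta_\kappa(A_n)\uparrow\theta_\kappa(A)$, the lower bound follows from the finite case. The upper bound is clear if $\theta_\kappa(A)=1$ or $\theta_\kappa(B)=0$, so assume that neither holds.

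Only finitely many sites can reach a given bounded space-time region along arrows, starting at time $0$. The event that infinitely many sites of $A$ have an infinite progeny is therefore almost surely equal to a tail event. As $\theta_\kappa(A)<1$, its probability is $0$, and so $\theta_\kappa(A\setminus A_n)\to0$. By the Markov property,
$$\P_\kappa\big(\xi^{A\setminus A_n}_t\cap B\ne\varnothing\big)\le\frac{\theta_\kappa(A\setminus A_n)}{\min_{b\in B}\theta_\kappa(b)}$$
for all $t$. The upper bound thus also follows from the finite case. The statement on invariant measures is obtained by integrating over $A$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{strong}]
Part (1) follows from Theorem~\ref{main}, applied to a pair $\kappa_0<\kappa$ with $\kappa_0>\kappa_c$.

Fix $o\in V$, and suppose that $\theta_\kappa(o)>0$. The event that an open path of infinite duration starts somewhere at time $t$ is increasing in $t$, and its probability does not depend on $t$. By ergodicity in time, this probability is $1$. Thus $\theta_\kappa(B^o_n)\to1$.

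Suppose now that~\eqref{limit} holds. The process $\xi^A$ meets $B^o_n$ at arbitrarily large times with probability at least $\theta_\kappa(A)\theta_\kappa(B^o_n)$. On this event, by the conditional Borel--Cantelli lemma, it almost surely covers any given finite set at arbitrarily large times. Letting $n\to\infty$, we see that this happens almost surely on the event of survival. This proves (2).

For (3), we argue as for the left-continuity of the recurrence probability in~\cite{SS2}. Suppose that~\eqref{limit} holds at $\kappa$, and let $\kappa_c<\kappa_0<\kappa$. The probability that $\xi^x$ covers $B^o_n$ before a given time is continuous in the intensity. By the previous paragraph and the Markov property,
$$\lim_{\kappa_1\uparrow\kappa}\theta_{\kappa_1}(x)\ge\theta_\kappa(x)\,\theta_{\kappa_0}(B^o_n).$$
Letting $n\to\infty$ shows that $\kappa$ is regular.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{stat}]
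The function $\kappa\mapsto\int\theta_\kappa(0)\,d\nu$ is nondecreasing. If it is left-continuous at $\kappa$, then by monotone convergence and stationarity, $\kappa$ is regular for $\nu$-almost every environment.
\end{proof}

\section{Crossings and lifetimes}\label{sec:cross}

It remains to prove Proposition~\ref{cross}. We first extract, from a connection of small probability, a long connection whose probability is much larger. We then describe a restart procedure, in which many disjoint regions store the infection and send it back to one site. Finally, we find a scale at which this procedure can be run.

We shall twice use the following discretization of the process in a finite set $\Lambda$, with time step $\Delta$. The vertices are the pairs $(x,k)$. The \emph{vertical} edge from $(x,k)$ to $(x,k+1)$ is open with probability $1-e^{-s}\mu_x\Delta$. For neighbours $x$ and $y$, the \emph{diagonal} edge from $(x,k)$ to $(y,k+1)$ is open with probability $e^s\kappa\lambda_{\{x,y\}}\Delta$. All edges are independent. As $\Delta\to0$, the resulting finite Markov chains converge to the contact process in $\Lambda$, and the connection probabilities converge uniformly in $s$ and on bounded time intervals.

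\subsection{A lemma on pivotal edges}

\begin{lemma}\label{pivot}
Let $U$ be large, $\eta\ge U^{-1/2}$, and let $\Lambda$ be finite. Suppose that $K^s_\Lambda(x,y;t)\ge e^{-3U}$. Among the triples $(v,w,r)$ with $r\le t$ and $K^{s+\eta}_\Lambda(v,w;r)\ge U^{-6}$,
\begin{enumerate}
\item there is one with $d(v,w)\ge d(x,y)/U^2-3$;
\item there is one with $r\ge t/U^2-3$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work in the discretized model with $\Delta=t/n$ small, and put $N=U^2$. Let $\cE$ be the event that the source $(x,0)$ is joined to the target $(y,n)$. Give weight $1$ to the diagonal edges and weight $\Delta$ to the vertical edges. On $\cE$, let $W$ be the total weight of the pivotal edges. By Russo's formula, $\frac d{ds}\log\P(\cE)\ge c\,\E[W\mid\cE]$. There is therefore a parameter in $[s,s+\eta]$ at which $\E[W\mid\cE]\le CU^{3/2}$. We fix this parameter.

All the open paths from the source to the target use the pivotal edges, in the same order. Consider a pair $(a,b)$ of distinct vertices with no pivotal edge between them, where $a$ is the source or the head of a pivotal edge, and $b$ is the target or the tail of a later pivotal edge. We call such a pair a \emph{sausage}. By Menger's theorem, two edge-disjoint open paths go from $a$ to $b$. At least one of them starts with a diagonal edge, and at least one ends with a diagonal edge.

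\emph{There are few sausages.} Let $S$ be their number. Each sausage has an open, nonpivotal diagonal edge leaving $a$. Closing this edge preserves $\cE$ and keeps the pivotal edges pivotal, and it multiplies the probability of a configuration by at least $c/\Delta$. Since there are at most $W/\Delta$ pivotal edges,
$$\E[S;\cE]\le C\Delta\,\E[1+W/\Delta;\cE].$$
By Markov's inequality, $\P(W\le N,\ S\le N\mid\cE)\ge1/2$.

\emph{The sausages have large probability.} Call a pair $a=(v,k)$, $b=(w,k')$ \emph{weak} if $\P((v',k+1)\to(w',k'-1))\le U^{-6}$ for all $v'\in B^v_1\cap\Lambda$ and $w'\in B^w_1\cap\Lambda$. Fix a weak pair. Let $F$ be the event that both of the following hold.
\begin{itemize}
\item The source is joined to $a$. The pivotal edges of this connection have total weight at most $N$, and one of them ends at $a$, unless $a$ is the source.
\item The symmetric property holds for the connection from $b$ to the target.
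\end{itemize}
The event $F$ depends only on the edges before time $k$ and after time $k'$. Condition on these edges. Let $H$ be the decreasing event that every open path from the source to the target goes through $a$ and $b$. If $(a,b)$ is a sausage and $W\le N$, then $F$ and $H$ occur.

Number the two disjoint paths so that the second one starts with a diagonal edge. We apply Reimer's inequality~\cite{Re}, which bounds the probability that two arbitrary events occur disjointly by the product of their probabilities. One event is the existence of the second path. The other is the intersection of $H$ with the existence of the first path; note that $H$ is witnessed by closed edges.

If the second path also ends with a diagonal edge, the bound is $C\Delta^2U^{-6}\,\P(H,\,a\to b)$. Otherwise, the first path ends with a diagonal edge $h$, and the bound is $C\Delta U^{-6}\sum_h\P(H,\,a\to b\text{ through }h)$. By closing $h$ when it is not pivotal, we get
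$$\P(H,\,a\to b\text{ through }h)\le C\Delta\,\P(H,\,a\to b)+\P(H,\,a\to b,\ h\text{ is pivotal}).$$
Let $\chi_b$ be the indicator that a diagonal pivotal edge ends at $b$. Integrating over the conditioning,
$$\P\big((a,b)\text{ is a sausage},\ W\le N\big)\le CU^{-6}\,\E\big[\Delta(\Delta+\chi_b);\ F,\ H,\ a\to b\big].$$

We now sum over the weak pairs. The event on the right implies $\cE$. It also implies that $a$ is the source or the head of a pivotal edge, and that the pivotal weight before $a$ is at most $N$. In a given configuration, at most $1+N/\Delta$ vertices $a$ have these properties. Likewise, the sum of $\Delta+\chi_b$ over the possible $b$ is at most $CN$. Hence
$$\P(W\le N\text{ and some sausage is weak}\mid\cE)\le CU^{-6}N^2<1/2 .$$

\emph{Conclusion.} There is a configuration in $\cE$ with $W\le N$, $S\le N$ and no weak sausage. In it, the pivotal edges account for a displacement at most $N$ and a duration at most $N$. If $d(x,y)>N$, some sausage thus has a displacement at least $d(x,y)/N-1$. If $t>N$, some sausage has a duration at least $t/N-1$. These sausages are not weak, and we obtain the two triples by letting $\Delta\to0$ along a subsequence. In the remaining cases, the triple $(x,x,0)$ is suitable.
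\end{proof}

\subsection{A restart procedure}
In this subsection, the parameter is fixed and all processes are in a finite set $\Lambda$.

\begin{lemma}\label{restart}
Let $v\in\Lambda$, let $S_1,\dots,S_M$ be disjoint subsets of $\Lambda$, and let $I_i\subset S_i$. Let $\sigma>0$, $0<\alpha\le1/2$ and $Q=\lceil32M/\alpha^4\rceil$. Let $Y$ and $Y'$ be independent copies of $\xi^v_\sigma$. Suppose that, for every $i$,
\begin{gather}
K_{S_i}(y,y;r)\ge\alpha\qquad\text{for all }y\in I_i\text{ and }r\in[\sigma,3Q\sigma],\label{store}\\
\P(Y\cap Y'\cap I_i\ne\varnothing)\ge\alpha^3.\label{load}
\end{gather}
Then, for every integer $n\ge1$, the process started from $\Lambda$ is alive at time $n\sigma$ with probability at least $\alpha^4/4-3n\exp(-\alpha^7M/32)$.
\end{lemma}

\begin{proof}
For $A\subset\Lambda$, put $f_i(A)=\P(A\cap I_i\cap Y'\ne\varnothing)$. By time reversal, this is the probability that the process started from $A\cap I_i$ infects $v$ at time $\sigma$. By~\eqref{load}, $\E f_i(Y)\ge\alpha^3$. Let $\zeta$ be the process in $S_i$ started from $A\cap I_i$. Condition on an independent $Y'$, and apply~\eqref{store} to one site of $A\cap I_i\cap Y'$. This gives
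\begin{equation}\label{memory}
\E f_i(\zeta_r)\ge\alpha f_i(A)\qquad\text{for }r\in[\sigma,3Q\sigma].
\end{equation}

Divide time into \emph{slots} of length $\sigma$. Group them into \emph{periods} of $Q$ slots, numbered from $0$. A period is \emph{active} if $v$ is infected at the beginning of at least $M$ of its slots. We claim that, for every $k$,
\begin{equation}\label{renew}
\P(\text{period $k$ is active and period $k+2$ is not})\le3\exp(-\alpha^7M/32).
\end{equation}

\emph{Loading.} For $i\le M$, consider the $i$-th slot of period $k$ at the beginning of which $v$ is infected, if there is one. Let $A_i$ be the progeny of this infection at the end of the slot. We say that $S_i$ is \emph{loaded} if $f_i(A_i)\ge\alpha^3/2$. Given the past of the slot, this has probability at least $\alpha^3/2$. By~\eqref{count}, the probability that period $k$ is active and that at most $\alpha^3M/8$ sets are loaded is at most $e^{-\alpha^3M/8}$.

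\emph{Storing.} When $S_i$ is loaded, we follow the process $\zeta^i$ in $S_i$ that starts from $A_i\cap I_i$. We call it \emph{useful} if the average of $f_i(\zeta^i)$ over the beginnings of the slots of period $k+2$ is at least $\alpha^4/4$. By~\eqref{memory}, this average has conditional mean at least $\alpha^4/2$. Thus $\zeta^i$ is useful with conditional probability at least $\alpha^4/4$. The sets $S_i$ are disjoint, so Lemma~\ref{attempts} applies. The probability that more than $\alpha^3M/8$ sets are loaded and that no $\zeta^i$ is useful is at most $\exp(-\alpha^7M/32)$.

\emph{Returning.} For each slot of period $k+2$, consider the conditional probability, given the past of the slot, that $v$ is infected at its end. If some $\zeta^i$ is useful, these probabilities add up to at least $\alpha^4Q/4\ge8M$. By~\eqref{count}, outside an event of probability at most $e^{-2M}$, the site $v$ is then infected at the end of more than $2M$ of these slots, and period $k+2$ is active. This proves~\eqref{renew}.

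Finally, $f_1(\Lambda)\ge\alpha^3$, so that $S_1$ is loaded at time $0$. By the last two steps, period $2$ is active with probability at least $\alpha^4/4-e^{-2M}$. It remains to apply~\eqref{renew} to $k=2,4,\dots,2n-2$.
\end{proof}

\subsection{Proof of Proposition~\ref{cross}}
All processes are in $\Lambda$ unless stated otherwise. Put
$$\alpha=U^{-C_1},\qquad M=\lceil U^2/\alpha^7\rceil,\qquad J=\lceil(\log U)^7\rceil,\qquad \eta=\frac{\eps}{3(J+1)},$$
where the constant $C_1\ge13$ will be chosen below, independently of $M$. For $j\ge0$, define
$$s_j=s+j\eta,\qquad \ell_j=\frac{\exp((\log U)^{10})}{(U^3M)^j},\qquad \log t_j=U\big(1-(\log U)^{-5}\big)^j .$$
For $U$ large, we have $\eta\ge U^{-1/2}$, and $\log\ell_j\ge\frac12(\log U)^{10}$ for all $j\le J$.

\medskip
\noindent\emph{Step 1: choice of the scale.} A \emph{$j$-crossing} is a triple $(x,y,t)$ with
$$d(x,y)\ge\ell_j,\qquad t\le t_j,\qquad K^{s_j}_\Lambda(x,y;t)\ge e^{-3U}.$$
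By hypothesis, there is a $0$-crossing. By~\eqref{speed}, the existence of a $j$-crossing with $j\le J$ forces $t_j\ge c\ell_j$, and therefore
\begin{equation}\label{slow}
\log t_j\ge\tfrac13(\log U)^{10}.
\end{equation}
Since $\log t_J<1$, there is no $J$-crossing. Fix $j<J$ such that there is a $j$-crossing but no $(j+1)$-crossing.

By Lemma~\ref{pivot}(1), there are sites $v,w$ and a time $t'\le t_j$ with
$$K^{s_{j+1}}_\Lambda(v,w;t')\ge U^{-6},\qquad d(v,w)\ge\ell_j/U^2-3\ge3(M+1)\ell_{j+1}.$$
For $1\le i\le M$, let
$$S_i=\{z\in\Lambda:\ 3i\ell_{j+1}\le d(v,z)<3(i+1)\ell_{j+1}\}.$$
Every path from $v$ to $w$ has a portion inside $S_i$ whose ends are at distance at least $\ell_{j+1}$.

There is no $(j+1)$-crossing. By~\eqref{local} and a union bound, the $\P^{s_{j+1}}$-probability that some open path in $\Lambda\times[0,t_j]$ moves a distance $\ell_{j+1}$ within a time $t_{j+1}/2$ is at most
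\begin{equation}\label{fast}
C|\Lambda|^2e^{2U}e^{-3U}\le e^{-U/3}.
\end{equation}
Outside this event, a path from $(v,0)$ to $(w,t')$ spends a time at least $t_{j+1}/2$ in each $S_i$ without interruption.

\medskip
\noindent\emph{Step 2: the sets $I_i$.} Let $I_i$ be the set of $y\in S_i$ such that
\begin{equation}\label{defI}
K^{s_{j+2}}_{S_i}(y,y;r)\ge U^{-12}\qquad\text{for some }r\in[t_{j+1}/U^3,\ t_{j+1}].
\end{equation}
Put $t''=\lfloor t_{j+1}/4\rfloor$. For all $x,y\in S_i\setminus I_i$, we have $K^{s_{j+1}}_{S_i\setminus I_i}(x,y;t'')<e^{-3U}$. Otherwise, Lemma~\ref{pivot}(2) in $S_i\setminus I_i$ and~\eqref{return} would give a site of $S_i\setminus I_i$ that satisfies~\eqref{defI}.

By a union bound, the $\P^{s_{j+1}}$-probability that some open path in $\Lambda\times[0,t_j]$ stays in one of the sets $S_i\setminus I_i$ for a time $t_{j+1}/2$ is at most $e^{-U/3}$. Combine this with~\eqref{fast}, and then return from $w$ to $v$. For each $i$, we obtain, at parameter $s_{j+1}$ and hence at parameter $s+\eps$,
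\begin{equation}\label{loop}
\P\big(\text{some open path from $(v,0)$ to $(v,2t')$ visits }I_i\big)\ge U^{-12}/2\ge\alpha .
\end{equation}

\medskip
\noindent\emph{Step 3: the sites of $I_i$ live long.} Let $y\in I_i$, with $r$ as in~\eqref{defI}. Note that $s_{j+2}\le s+\eps/3$. The intervals $[nre^{-\eps/3},nre^{\eps/3}]$ overlap for $n\ge C$. By concatenation and~\eqref{change}, there is therefore an even integer $g\in[r,Cr]$ such that
$$K^{s+2\eps/3}_{S_i}(y,y;r')\ge U^{-C_0}\qquad\text{for all }r'\in[g/2,2g],$$
where $C_0\ge5$ depends only on $\eps$. We choose $C_1=3C_0$.

By~\eqref{slow}, we have $g\le Ct_{j+1}\le t_j$ and
$$\log g\ge\big(1-(\log U)^{-5}\big)\log t_j-3\log U .$$
Apply Lemma~\ref{prolong} with $\beta=U^{-C_0}$ and sprinkling $\eps/3$. Here $\Gamma=\log g/(C_0(\log U)^3)$, so that $\log g+\Gamma\ge\log t_j+(\log U)^6$, again by~\eqref{slow}. We obtain
\begin{equation}\label{range}
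K^{s+\eps}_{S_i}(y,y;r')\ge\alpha\qquad\text{for all }r'\in\big[t_j,\ t_j\exp((\log U)^6)\big].
\end{equation}
Put $\sigma=4t_j$. Since $Q$ is bounded by a fixed power of $U$, condition~\eqref{store} holds at parameter $s+\eps$.

\medskip
\noindent\emph{Step 4: the sets $I_i$ can be loaded.} We now work at parameter $s+\eps$. Let $X$ be the set of sites that $\xi^v$ infects by time $2t_j$, and let $X'$ be an independent copy of $X$.

We use the inequality of van den Berg and Kesten~\cite{BK} in its form for unions. For increasing events $A_y$ and $B_y$ in a finite product of Bernoulli variables, the probability that $A_y$ and $B_y$ occur disjointly for some $y$ is at most the probability that, for some $y$, the event $A_y$ occurs in one configuration and $B_y$ occurs in an independent one. (This is what the usual proof gives, by doubling one variable at a time.)

In the discretized model, let $A_y$ be the event that $(v,0)$ is joined to some point above $y$ by time $2t'$. Let $B_y$ be the event that some point above $y$, at a nonnegative time, is joined to $(v,2t')$. The event in~\eqref{loop} implies that $A_y$ and $B_y$ occur disjointly for some $y\in I_i$. Letting $\Delta\to0$ and reversing time in the second configuration, we get
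$$\P(X\cap X'\cap I_i\ne\varnothing)\ge\alpha .$$
For a deterministic set $F\subset I_i$, the Markov property at the first infection of $F$, together with~\eqref{range}, gives
$$\P(\xi^v_\sigma\cap F\ne\varnothing)\ge\alpha\,\P(X\cap F\ne\varnothing).$$
Apply this to each of the two independent copies in turn, conditionally on the other. This proves~\eqref{load}.

\medskip
We can now apply Lemma~\ref{restart} with $n=\lceil e^U\rceil$. Since $\sigma\ge1$ and $\alpha^7M\ge U^2$, the process in $\Lambda$ started from $\Lambda$ is alive at time $e^U$ with probability at least $\alpha^4/4-3ne^{-U^2/32}\ge U^{-C}$. \qed

\medskip
\noindent\textbf{Remark.} The growth of $G$ matters most in Step 3 of the proof of Theorem~\ref{main}. There, the cost of reaching one particular anchor is a power of the volume of a ball, and it must be smaller than the gain given by Lemma~\ref{prolong}. We do not know whether Theorem~\ref{cc} holds on all graphs of subexponential growth.

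\section*{Appendix: proof of Proposition~\ref{sharp}}

The difficulty is that a connection may require a Poisson point to fall in a very short time interval, and such requirements do not produce sharp thresholds. We show that they cost at most a factor $\log U$.

A \emph{block} consists of the marks above one site, or of the arrows above one oriented edge, in a time \emph{layer} $[k,k+1)$. The blocks are independent. Let $f=\1_\cE$. For a block $i$, let $q_i$ be the conditional probability of $\cE$ given all the other blocks. Put $\mathcal I_i=\E[\mathrm{Ent}(q_i)]$, where $\mathrm{Ent}$ is the binary entropy, and let $\mathcal I=\sum_i\mathcal I_i$.

We use the following result of Keller~\cite[Section~3]{Ke}. For a measurable Boolean function with mean $p$ on $[0,1]^N$, and hence on any finite product of standard probability spaces,
$$\max_i\mathcal I_i\le\rho\quad\Longrightarrow\quad\mathcal I\ge c\,p(1-p)\log(1/\rho).$$
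By rotation invariance, $\mathcal I_i\le\mathcal I/n$. Distinguishing between $\mathcal I\le\sqrt n$ and $\mathcal I>\sqrt n$, we obtain $\mathcal I\ge c\,p(1-p)\log n$. It thus suffices to prove that
\begin{equation}\label{compare}
\mathcal I\le C(\log U)\,p'(s)+e^{-2U}.
\end{equation}

\medskip
\noindent\emph{Entropy and gaps.} Fix a block $i$, and let $k$ be its number of points. Let $f'$ be the value of $f$ when the block is replaced by an independent copy. Put $\pi=q_i$ if $f=1$, and $\pi=1-q_i$ otherwise. Given the other blocks, the variable $\1_{\{f\ne f'\}}\log(1/\pi)$ has mean
$$q_i(1-q_i)\log\frac1{q_i(1-q_i)}\ge c\,\mathrm{Ent}(q_i).$$
Hence $\mathcal I_i\le C\,\E[\1_{\{f\ne f'\}}\log(1/\pi)]$.

Consider the configuration that contains both copies of the block. A mark touches one site and an arrow touches two. The \emph{order type} of the configuration is the list of the points of each block and each copy, together with, for each site and each layer, the order in time of the points that touch this site. It determines $f$, $f'$ and $k$. It also generates a partial order on the points of each layer.

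For a point $z$ of the original block $i$, let $\gamma_z$ be its distance in time to the nearest of the following: the two ends of the layer, and the other points that touch a common site with $z$. Moving each such $z$ by less than $\gamma_z/2$ does not change $f$. An independent copy of the block is of this form with probability at least $c\prod_z(c\gamma_z)$. Therefore
$$\log(1/\pi)\le C+\sum_z\log(C/\gamma_z).$$

Let $N_z$ be the number of points of the layer that are comparable with $z$, including $z$. Condition on the order type and on the times of all the other points. The times of these $N_z$ points are then uniformly distributed on a convex set, on which $\gamma_z$ is a nonnegative concave function.

The supremum of this function is at least $1/4$. To see it, identify the layer with $[0,1)$. Move each point below $z$ from $r$ to $r/4$, each point above $z$ from $r$ to $1-(1-r)/4$, and $z$ itself to $1/2$. This preserves the order type. Contracting the convex set towards the point so obtained, we get, for $0<x<1/4$,
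$$\P(\gamma_z<x\mid\text{order type})\le1-(1-4x)^{N_z}\le4N_zx .$$
Thus $\E[\log(1/\gamma_z)\mid\text{order type}]\le1+\log(4N_z)$. With $N_*=\max_zN_z$, and $N_*=0$ if the block is empty, we conclude that
$$\mathcal I_i\le C\,\E\big[\1_{\{f\ne f'\}}(1+k)\log(2+N_*)\big].$$

If a point at distance more than $U+2$ from the block is comparable with one of its points, then the layer contains a sequence of at least $U$ arrows, monotone in time, along a path that starts at the block. This has probability at most $C^U/\lfloor U\rfloor!$. The number of points within distance $U+2$ is a Poisson variable with mean at most $CU^D$. Hence $\P(N_*>U^{D+2})\le e^{-100U}$ for $U$ large. Also, $N_*$ is at most the number of points of the layer, whose mean is at most $Ce^U$. There are at most $Ce^{4U}$ blocks. By the Cauchy--Schwarz inequality,
\begin{equation}\label{entropy}
\mathcal I\le C(\log U)\sum_i\E\big[(1+k)\1_{\{f\ne f'\}}\big]+e^{-2U},
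\end{equation}
where $k$ and $f'$ refer to block $i$.

\medskip
\noindent\emph{Comparison with the derivative.} Let $f_0$ be the value of $f$ when block $i$ is emptied, and let $b_j=\P(f\ne f_0\mid k=j)$. By monotonicity, $0=b_0\le b_1\le\cdots$. Since $\1_{\{f\ne f'\}}\le\1_{\{f\ne f_0\}}+\1_{\{f'\ne f_0\}}$, and $f'$ is independent of $k$ given the other blocks,
$$\E\big[(1+k)\1_{\{f\ne f'\}}\big]\le C\,\E[k\,b_k].$$
A Poisson variable with bounded mean satisfies $\E[k;\,k\ge j]\le Cj\,\P(k=j)$ for all $j\ge1$. Summing by parts, we obtain $\E[k\,b_k]\le C\,\E[k(b_k-b_{k-1})]$. The last expectation is exactly the contribution of block $i$ to $p'(s)$, both for a block of arrows and for a block of marks. Summing over $i$ in~\eqref{entropy} gives~\eqref{compare}. \qed

\end{document}
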